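\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pt}{\partial}

\begin{document}
\title{Rayleigh's inequality for clamped plates under compression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the first eigenvalue of $\Delta^2+\tau\Delta$ with clamped boundary conditions on open sets of given volume in $\R^n$. For $n\geq 8$ we prove that the ball is the only minimizer for every compression $\tau$ between zero and the buckling load of the ball, and on an explicit larger interval. We also show that, as $n\to\infty$, the compression at which the ball first ceases to be optimal is asymptotic to twice its buckling load.
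\end{abstract}

\maketitle

\section{Introduction}

A thin elastic plate which is clamped along its edge has a lowest frequency of vibration. When the plate is compressed in its own plane this frequency drops, and at a critical compression, the buckling load, it reaches zero. If the plate occupies an open set $\Omega\subset\R^n$ and the compression is $\tau\geq0$, the square of the frequency is the first eigenvalue $\Gamma(\Omega,\tau)$ of
\begin{equation}\label{eq:pde}
\Delta^2u+\tau\Delta u=\Gamma u\ \text{ in }\Omega,\qquad u=|\nabla u|=0\ \text{ on }\pt\Omega .
\end{equation}
One would like to know for which $\tau$ the ball minimizes $\Gamma(\Omega,\tau)$ among sets of given volume.

Two values of $\tau$ have a long history. For $\tau=0$ the question is Rayleigh's conjecture. After the work of Szeg\H{o} \cite{Sz} and Talenti \cite{T}, it was proved by Nadirashvili \cite{N} for $n=2$ and by Ashbaugh and Benguria \cite{AB} for $n=2,3$. Recent preprints of Suragan \cite{Su} and of Dai, Sun and Zhang \cite{DSZ1,DSZ2} cover the remaining dimensions. When $\tau$ is the buckling load of the ball, the question is the conjecture of P\'olya and Szeg\H{o} \cite{PS}, for which proofs have also just appeared; see \cite{DSZ3,DSZ4} and the account in \cite{Mo}.

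Much less is known for other compressions. The two results above do not settle the values in between, because the eigenvalue of the ball is concave in $\tau$ and interpolation only gives its chord as a lower bound. In the plane, Ashbaugh, Benguria and Mahadevan \cite{ABM} proved that the disk is optimal for sufficiently small $\tau$, while the computations of Antunes, Buoso and Freitas \cite{ABF} indicate that other shapes are better for large $\tau$. Mortazavi \cite{Mo} has recently treated a different functional, the compliance under a bounded load, up to the buckling load for $n\leq16$. For the eigenvalue in dimensions $n\geq4$ we know of no sharp result apart from the two special values of $\tau$.

Here we answer the question on the whole interval between these two values, and beyond it, for all $n\geq8$. By scaling we may fix the volume to be that of the unit ball $B$. Let $j_{\nu,k}$ be the $k$-th positive zero of the Bessel function $J_\nu$, and put
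\[
\lambda_k=j_{n/2-1,k}^2,\qquad \Lambda_n=j_{n/2,1}^2,\qquad
\tau_n=\frac{2(n-5)}{n-3}\,2^{2/n}\lambda_1 .
\]
Thus $\lambda_1<\lambda_2<\cdots$ are the \emph{radial} Dirichlet eigenvalues of $-\Delta$ on $B$, and $\Lambda_n$ is the buckling load of $B$.

\begin{thm}\label{thm1}
Let $n\geq6$ and $0\leq\tau\leq\tau_n$. Then every open set $\Omega\subset\R^n$ with $|\Omega|=|B|$ satisfies
\begin{equation}\label{eq:main}
\Gamma(\Omega,\tau)\geq\Gamma(B,\tau).
\end{equation}
If equality holds, then $\Omega$ is a ball up to a set of measure zero.
\end{thm}

The set $\Omega$ need not be bounded, connected or regular, and its first eigenfunction may change sign. We will check that $\tau_n>\Lambda_n$ for $n\geq8$, which gives the following.

\begin{cor}\label{cor1}
For $n\geq8$, the ball minimizes the first eigenvalue of the clamped plate at given volume for every compression between zero and its buckling load. It is the only minimizer, up to sets of measure zero.
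\end{cor}

For $n=6$ and $n=7$, Theorem \ref{thm1} reaches only $0.54\Lambda_6$ and $0.82\Lambda_7$, and our method gives no positive compression for $n\leq5$. In high dimensions, on the other hand, the range in Theorem \ref{thm1} is asymptotically the best possible.

\begin{thm}\label{thm2}
Let $n\geq2$ and $\tau=\lambda_1+\lambda_2$. Then \eqref{eq:main} fails for some open set $\Omega$ with $|\Omega|=|B|$. Consequently, if $T_n$ is the supremum of the numbers $T$ such that the ball is a minimizer for all $\tau\in[0,T]$, then
\[
\tau_n\leq T_n\leq\lambda_1+\lambda_2\quad(n\geq6),\qquad \lim_{n\to\infty}\frac{T_n}{\Lambda_n}=2 .
\]
\end{thm}

Let us describe the proof of Theorem \ref{thm1}. We minimize the Rayleigh quotient among all $H^2$ functions which vanish outside a set of measure $|B|$. After choosing a suitable origin, we deform a minimizer by applying one conformal transformation of $\Sp^{n-1}$ on every sphere $|x|=r$. This needs no regularity of the free boundary. When the second variations in the $n$ coordinate directions are added, the terms coming from the volume and from the $L^2$ norm cancel, and a first order form in the angular derivatives of the minimizer remains. Hardy's inequality and a theorem of Freitas and Henrot \cite{FH} show that this form has the wrong sign unless the minimizer is radial. Finally we rule out spherical shells, by an oscillation argument when the eigenvalue is negative.

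Adding second variations over the conformal vector fields of a sphere is a device of Simons \cite{S}, Lawson and Simons \cite{LS} and Xin \cite{X}. Such a sum was combined with a center of mass condition by Frank and Lieb \cite{FL} for sharp integral inequalities, and by Li and Xiong \cite{LX} for hypersurfaces of constant mean curvature. For the buckling problem, second domain variations at a smooth optimal set were studied by Stollenwerk and Wagner \cite{SW}.

Section \ref{sec2} contains the existence of a minimizer, the first variation formula and the conformal deformations. Theorem \ref{thm1} is proved in Section \ref{sec3}. In Section \ref{sec4} we derive Corollary \ref{cor1} and Theorem \ref{thm2}, and state what remains open.

\section{Preliminaries}\label{sec2}

\subsection{Notations and definitions}

Functions are real valued. Integrals are over $\R^n$ unless a domain is shown, and $\|\cdot\|$ is the $L^2$ norm. For $u\in H^2(\R^n)$ set
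\begin{equation}\label{eq:E}
E(u)=\|\Delta u\|^2-\tau\|\nabla u\|^2=\Big\|\Delta u+\frac\tau2u\Big\|^2-\frac{\tau^2}4\|u\|^2 .
\end{equation}
For an open set $\Omega$ of finite measure,
\[
\Gamma(\Omega,\tau)=\min\{E(u): u\in H_0^2(\Omega),\ \|u\|=1\}.
\]
The minimum exists because $H^2_0(\Omega)$ embeds compactly in $H^1_0(\Omega)$. Functions on $\Omega$ are extended by zero. We also define
\[
\A=\{u\in H^2(\R^n):|\{u\neq0\}|\leq|B|\},\qquad
\gamma=\inf\{E(u):u\in\A,\ \|u\|=1\},
\]
and $Q(u)=E(u)-\gamma\|u\|^2$, with associated bilinear form $Q(u,v)$. Then $Q\geq0$ on $\A$, and $-\tau^2/4\leq\gamma\leq\Gamma(\Omega,\tau)$ whenever $|\Omega|=|B|$. By a \emph{minimizer} in $\A$ we mean a nonzero $u\in\A$ with $Q(u)=0$.

We write $x=r\omega$ with $r=|x|$ and $\omega\in\Sp^{n-1}$. The gradient and the Laplacian of the unit sphere, acting in the variable $\omega$, are $\nabla_S$ and $\Delta_S$. The operators $L_{ij}=x_i\pt_j-x_j\pt_i$ are skew-adjoint on each sphere. They commute with $\Delta$, with $\Delta_S$ and with multiplication by radial functions, and
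\begin{equation}\label{eq:L}
\sum_{i<j}L_{ij}f\,L_{ij}g=\la\nabla_Sf,\nabla_Sg\ra,\qquad \sum_{i<j}L_{ij}^2=\Delta_S .
\end{equation}

Two known inequalities will be used. The first is Hardy's inequality: for $n\geq3$ and $w\in H^1(\R^n)$,
\begin{equation}\label{eq:hardy}
\int(\pt_rw)^2\geq\frac{(n-2)^2}4\int\frac{w^2}{r^2}.
\end{equation}
The second concerns the first twisted eigenvalue of a bounded open set $U\subset\R^n$, which is the minimum of $\|\nabla w\|^2/\|w\|^2$ over nonzero $w\in H^1_0(U)$ with $\int w=0$. Freitas and Henrot \cite{FH} proved that, among sets of given measure, it is smallest for the union of two disjoint equal balls. We need this in the following form.

\begin{lem}\label{lem:FH}
If $w\in H^1(\R^n)$, $|\{w\neq0\}|\leq|B|$ and $\int w=0$, then $\|\nabla w\|^2\geq2^{2/n}\lambda_1\|w\|^2$.
\end{lem}

\begin{proof}
Replace the positive and negative parts of $w$ by their symmetric decreasing rearrangements, placed in two disjoint balls of total measure $|B|$. This preserves $\int w$ and $\|w\|$ and does not increase $\|\nabla w\|$. Now apply \cite{FH}, and note that the first Dirichlet eigenvalue of a ball of measure $|B|/2$ is $2^{2/n}\lambda_1$.
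\end{proof}

Finally, let $\phi_1,\phi_2,\dots$ be orthonormal radial Dirichlet eigenfunctions of $B$, with $-\Delta\phi_k=\lambda_k\phi_k$. Since $\phi_k'(1)\neq0$, the function
\begin{equation}\label{eq:psi}
\psi=\phi_2'(1)\phi_1-\phi_1'(1)\phi_2\in H^2_0(B)
\end{equation}
has two nonzero coefficients.

\subsection{Existence of a minimizer}

Existence results of this type for $\tau=0$ can be found in \cite{Le}. In our setting there is a short direct proof.

\begin{prop}\label{prop:exist}
For every $\tau\geq0$ there is a minimizer in $\A$.
\end{prop}

\begin{proof}
Take $u_k\in\A$ with $\|u_k\|=1$ and $Q(u_k)\to0$. By \eqref{eq:E} the sequence is bounded in $H^2(\R^n)$. Put $q=2+4/n$. H\"older's inequality gives $1\leq|B|^{1/2-1/q}\|u_k\|_{L^q}$. Adding the Gagliardo--Nirenberg inequalities on the cubes $K$ of the unit lattice, we also have
\[
\|u_k\|_{L^q}^q\leq C\|u_k\|_{H^1}^2\,\sup_K\|u_k\|_{L^2(K)}^{4/n}.
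\]
So the supremum stays away from zero. After translations and passage to a subsequence, $u_k$ converges to some $u\neq0$ weakly in $H^2$, strongly in $H^1_{\rm loc}$ and almost everywhere. By Fatou's lemma $u\in\A$.

Let $0\leq\eta\in C_c^\infty(\R^n)$. The span of $u_k$ and $\eta u_k$ lies in $\A$, so $Q$ is nonnegative on it and
\[
Q(u_k,\eta u_k)^2\leq Q(u_k)Q(\eta u_k)\to0 .
\]
In the expansion of $Q(u_k,\eta u_k)$, the term $\int\eta(\Delta u_k)^2$ is weakly lower semicontinuous and all other terms converge. Hence $Q(u,\eta u)\leq0$. Taking $\eta(x)=\eta_0(x/R)$, with $\eta_0=1$ near the origin, and letting $R\to\infty$, we get $Q(u)\leq0$.
\end{proof}

\subsection{The first variation}

The next lemma is the standard Hadamard formula, in a form which does not require the eigenvalue to be simple.

\begin{lem}\label{lem:had}
Let $D$ be a bounded smooth domain with outer unit normal $N$, and let $v\in C^\infty(\overline D)$ solve \eqref{eq:pde} in $D$ with eigenvalue $c$. Suppose that $\Gamma(\Omega,\tau)\geq c$ for every open $\Omega$ with $|\Omega|=|D|$. Then
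\[
\int_{\pt D}(\Delta v)^2\la Z,N\ra=0
\]
for every smooth divergence free vector field $Z$ defined near $\overline D$.
\end{lem}

\begin{proof}
Extend $v$ smoothly past $\pt D$. Let $\Psi_t$ be the flow of $Z$ and $v_t=v\circ\Psi_{-t}$. Since $|\Psi_t(D)|=|D|$, the function
\[
h(t)=\int_{\Psi_t(D)}\big((\Delta v_t)^2-\tau|\nabla v_t|^2-cv_t^2\big)
\]
is nonnegative, and $h(0)=0$. On $\pt D$ we have $\nabla^2v=(\Delta v)N\otimes N$. Therefore $\dot v=-\la Z,\nabla v\ra$ satisfies $\dot v=0$ and $\pt_N\dot v=-\la Z,N\ra\Delta v$ there. By Green's formula and the equation,
\[
0=h'(0)=\int_{\pt D}(\Delta v)^2\la Z,N\ra+2\int_{\pt D}\Delta v\,\pt_N\dot v=-\int_{\pt D}(\Delta v)^2\la Z,N\ra.\qedhere
\]
\end{proof}

\subsection{Conformal transformations on concentric spheres}

Let $e_1,\dots,e_n$ be the coordinate vectors. For $1\leq a\leq n$ the maps
\[
\varphi^a_t(\omega)=\frac{\omega+\big((\cosh t-1)\omega_a+\sinh t\big)e_a}{\cosh t+\omega_a\sinh t}
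\]
form a one-parameter group of conformal transformations of $\Sp^{n-1}$. Its generator is $\nabla_S\omega_a=e_a-\omega_a\omega$, and the conformal factor of $\varphi^a_t$ is $(\cosh t+\omega_a\sinh t)^{-1}$. We extend these maps to $\R^n$ by
\[
\Phi^a_t(r\omega)=r\varphi^a_t(\omega).
\]
The Jacobian of $\Phi^a_{-t}$ is $J_a(t,\omega)=(\cosh t-\omega_a\sinh t)^{1-n}$. At $t=0$,
\begin{equation}\label{eq:J}
\pt_tJ_a=(n-1)\omega_a,\qquad \sum_a\pt_t^2J_a=\sum_a(n-1)(n\omega_a^2-1)=0 .
\end{equation}
For $u\in H^2(\R^n)$ put $u^a_t=u\circ\Phi^a_t$. The maps $\Phi^a_t$ are only Lipschitz at the origin, so we record why this is harmless.

\begin{lem}\label{lem:smooth}
Let $n\geq5$ and $u\in H^2(\R^n)$. Then $u^a_t\in H^2(\R^n)$, and $\|\Delta u^a_t\|^2$, $\|\nabla u^a_t\|^2$ and $\|u^a_t\|^2$ are smooth functions of $t$. Their derivatives at $t=0$ are continuous quadratic forms in $u\in H^2(\R^n)$.
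\end{lem}

\begin{proof}
First let $u\in C_c^\infty(\R^n\setminus\{0\})$. Since $\Phi^a_t$ is homogeneous of degree one, the chain rule and a change of variables give
\[
\|\Delta u^a_t\|^2=\int\Big(\sum_{i,j}p_{ij}(t,\omega)\,\pt_i\pt_ju+\sum_iq_i(t,\omega)\frac{\pt_iu}r\Big)^2J_a(t,\omega)\,dx,
\]
where $p_{ij}$ and $q_i$ are smooth on $\R\times\Sp^{n-1}$ and independent of $u$. There are similar formulas, without the factor $1/r$, for the other two norms. By \eqref{eq:hardy} we have $\|\nabla u/r\|\leq C\|u\|_{H^2}$. Since $C_c^\infty(\R^n\setminus\{0\})$ is dense in $H^2(\R^n)$ for $n\geq5$, composition with $\Phi^a_t$ is bounded on $H^2(\R^n)$ and the formulas hold for all $u$. They may be differentiated in $t$ under the integral sign.
\end{proof}

\section{Optimality of the ball}\label{sec3}

Throughout this section $n\geq6$ and $0\leq\tau\leq\tau_n$. We write
\[
\kappa=2-\frac4{n-3}=\frac{2(n-5)}{n-3},\qquad X_af=\la\nabla_S\omega_a,\nabla_Sf\ra .
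\]
For smooth $u$, the first and second derivatives of $u^a_t$ at $t=0$ are $X_au$ and $X_a^2u$.

\begin{lem}\label{lem:comm}
For smooth functions on $\R^n\setminus\{0\}$ we have
\begin{equation}\label{eq:X}
\sum_a\omega_aX_af=0,\qquad\sum_aX_af\,X_ag=\la\nabla_Sf,\nabla_Sg\ra,\qquad\sum_aX_a^2f=\Delta_Sf,
\end{equation}
and
\begin{equation}\label{eq:comm}
\Delta(X_af)=X_a\Big(\Delta f+\frac{n-3}{r^2}f\Big)-\frac{2\omega_a}{r^2}\Delta_Sf .
\end{equation}
\end{lem}

\begin{proof}
The function $X_af$ is the $a$-th Euclidean component of the tangent vector $\nabla_Sf$. This gives the first two identities. The spherical Hessian of $\omega_a$ is $-\omega_a$ times the metric. Hence
\[
X_a^2f=\nabla_S^2f(\nabla_S\omega_a,\nabla_S\omega_a)-\omega_aX_af,
\]
and the third identity follows by summation. The Ricci curvature of $\Sp^{n-1}$ is $n-2$, so Bochner's formula yields
\begin{align*}
\Delta_S(X_af)&=-(n-1)X_af+X_a\Delta_Sf-2\omega_a\Delta_Sf+2(n-2)X_af\\
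&=X_a\Delta_Sf+(n-3)X_af-2\omega_a\Delta_Sf .
\end{align*}
As $X_a$ commutes with $\pt_r$ and with multiplication by radial functions, we obtain \eqref{eq:comm}.
\end{proof}

For $u\in H^2(\R^n)$ and $i<j$ define
\[
w_{ij}=\frac{L_{ij}u}r=\omega_i\pt_ju-\omega_j\pt_iu .
\]
By \eqref{eq:hardy}, the map $u\mapsto w_{ij}$ is continuous from $H^2(\R^n)$ to $H^1(\R^n)$. We regard $w=(w_{ij})_{i<j}$ as a vector valued function.

\begin{lem}\label{lem:trace}
For every $u\in H^2(\R^n)$,
\begin{multline}\label{eq:trace}
\sum_{a=1}^n\frac{d^2}{dt^2}\Big|_{t=0}E(u^a_t)\\
=-2(n-3)\int\Big(2|\pt_rw|^2+\kappa\frac{|\nabla_Sw|^2}{r^2}-(n-1)\frac{|w|^2}{r^2}-\tau|w|^2\Big).
\end{multline}
\end{lem}

\begin{proof}
Both sides are continuous on $H^2(\R^n)$, by Lemma \ref{lem:smooth} and \eqref{eq:hardy}. So we may assume that $u\in C_c^\infty(\R^n\setminus\{0\})$.

For the gradient term, Lemma \ref{lem:comm} and \eqref{eq:L} give
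\begin{align}
\frac12\sum_a\frac{d^2}{dt^2}\Big|_{t=0}\|\nabla u^a_t\|^2
&=-\sum_a\int X_au\,\Delta(X_au)-\int\Delta u\,\Delta_Su\nonumber\\
&=-(n-3)\int\frac{|\nabla_Su|^2}{r^2}=-(n-3)\int|w|^2.\label{eq:grad}
\end{align}

Next we square \eqref{eq:comm} and sum over $a$. The cross terms vanish by \eqref{eq:X}, so
\[
\sum_a\big(\Delta(X_au)\big)^2=\Big|\nabla_S\Delta u+\frac{n-3}{r^2}\nabla_Su\Big|^2+\frac4{r^4}(\Delta_Su)^2 .
\]
Moreover $\sum_a\int\Delta u\,\Delta(X_a^2u)=-\int|\nabla_S\Delta u|^2$. Adding these, we find
\begin{multline}\label{eq:lap}
\frac12\sum_a\frac{d^2}{dt^2}\Big|_{t=0}\|\Delta u^a_t\|^2\\
=\int\Big(2(n-3)\frac{\la\nabla_S\Delta u,\nabla_Su\ra}{r^2}+(n-3)^2\frac{|\nabla_Su|^2}{r^4}+4\frac{(\Delta_Su)^2}{r^4}\Big).
\end{multline}
We express the three terms through $w$, using \eqref{eq:L}. Since $L_{ij}\Delta u=\Delta(rw_{ij})$,
\begin{align*}
\int\frac{\la\nabla_S\Delta u,\nabla_Su\ra}{r^2}
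&=\int\Big(\la w,\Delta w\ra+\frac{\pt_r|w|^2}r+(n-1)\frac{|w|^2}{r^2}\Big)\\
&=-\int|\nabla w|^2+\int\frac{|w|^2}{r^2}.
\end{align*}
For the other two terms we have
\[
\int\frac{|\nabla_Su|^2}{r^4}=\int\frac{|w|^2}{r^2},\qquad
\int\frac{(\Delta_Su)^2}{r^4}=\sum_{i<j}\int\frac{|\nabla_SL_{ij}u|^2}{r^4}=\int\frac{|\nabla_Sw|^2}{r^2}.
\]
Thus \eqref{eq:lap} equals
\[
-(n-3)\int\Big(2|\pt_rw|^2+\kappa\frac{|\nabla_Sw|^2}{r^2}-(n-1)\frac{|w|^2}{r^2}\Big).
\]
Together with \eqref{eq:grad}, this proves \eqref{eq:trace}.
\end{proof}

\begin{lem}\label{lem:radial}
Every minimizer in $\A$ is radially symmetric about some point.
\end{lem}

\begin{proof}
Let $u$ be a minimizer and $G=\{u\neq0\}$, so that $0<|G|\leq|B|$. By dominated convergence, the function
\[
m(y)=\int_G(|x-y|-|x|)\,dx
\]
is of class $C^1$ on $\R^n$ and satisfies $m(y)/|y|\to|G|$ as $|y|\to\infty$. So it has a minimum point, which we take as the origin. Then
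\begin{equation}\label{eq:center}
\int_G\omega\,dx=0 .
\end{equation}

The set $\{u^a_t\neq0\}$ has measure $\int_GJ_a(t,\omega)\,dx$. Write this measure as $\theta_a(t)^n|G|$. By \eqref{eq:J} and \eqref{eq:center},
\begin{equation}\label{eq:theta}
\theta_a(0)=1,\qquad\theta_a'(0)=0,\qquad\sum_a\theta_a''(0)=0 .
\end{equation}
Similarly $\|u^a_t\|^2=\int u^2J_a$, and so $\sum_a\frac{d^2}{dt^2}\big|_{t=0}\|u^a_t\|^2=0$.

The function $x\mapsto u^a_t(\theta_a(t)x)$ belongs to $\A$. Evaluating $Q$ on it and multiplying by $\theta_a^n$, we get
\[
F_a(t):=\theta_a^4\|\Delta u^a_t\|^2-\tau\theta_a^2\|\nabla u^a_t\|^2-\gamma\|u^a_t\|^2\geq0=F_a(0).
\]
Hence $F_a''(0)\geq0$. In view of \eqref{eq:theta}, summation gives
\[
0\leq\sum_aF_a''(0)=\sum_a\frac{d^2}{dt^2}\Big|_{t=0}E(u^a_t).
\]
So the integral on the right of \eqref{eq:trace} is at most zero. We split $2=\kappa+\frac4{n-3}$ in its first term and apply \eqref{eq:hardy} to the second part. Since
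\[
\frac{(n-2)^2}{n-3}-(n-1)=\frac1{n-3},
\]
the result is
\begin{equation}\label{eq:key}
\kappa\int|\nabla w|^2-\tau\int|w|^2+\frac1{n-3}\int\frac{|w|^2}{r^2}\leq0 .
\end{equation}

Now $\nabla u=0$ almost everywhere outside $G$, so each $w_{ij}$ vanishes almost everywhere outside $G$. In particular it is integrable. It has mean zero on almost every sphere centered at the origin, and hence $\int w_{ij}=0$. Lemma \ref{lem:FH} gives
\[
\kappa\int|\nabla w|^2\geq\tau_n\int|w|^2\geq\tau\int|w|^2 .
\]
Then \eqref{eq:key} forces $w=0$. Thus $L_{ij}u=0$ for all $i<j$, and $u$ is radial.
\end{proof}

From now on we place the center of symmetry at the origin, and we identify a radial function with its profile.

\begin{lem}\label{lem:shell}
Let $u$ be a radial minimizer in $\A$. Then there is a domain $D$, either a ball or a shell $\{a<|x|<b\}$ with $a>0$, such that $|D|=|B|$, $u\in H^2_0(D)$ and $u\neq0$ almost everywhere in $D$. Moreover $u\in C^\infty(\overline D)$, and $u$ solves \eqref{eq:pde} in $D$ with eigenvalue $\gamma$.
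\end{lem}

\begin{proof}
The profile of $u$ is of class $C^1$ on $(0,\infty)$. Let $(a,b)$ be a component of the open set where $(u,u')\neq(0,0)$. The zeros of $u$ in $(a,b)$ are isolated, so $u\neq0$ almost everywhere there, and $b<\infty$. Let $D$ be the corresponding shell, or the ball of radius $b$ if $a=0$. Then $|D|\leq|B|$.

Since $u$ and $u'$ vanish on $\pt D$, the function $v=u\mathbf 1_D$ lies in $H^2_0(D)$. Both $v$ and $u-v$ belong to $\A$, and $Q(v)+Q(u-v)=Q(u)=0$. So $Q(v)=0$. Increase the outer radius of $D$, if necessary, to obtain a domain $D'$ with $|D'|=|B|$. Then $v$ minimizes $Q$ on $H^2_0(D')$. Hence it solves \eqref{eq:pde} in $D'$ with eigenvalue $\gamma$, is smooth up to the boundary, and is real analytic in $D'$. In particular it cannot vanish on an open subset of $D'$. Therefore $D'=D$. As $u\in\A$, it follows that $u=v$.
\end{proof}

\begin{lem}\label{lem:ball}
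The domain $D$ in Lemma \ref{lem:shell} is a ball.
\end{lem}

\begin{proof}
Suppose that $D=\{a<|x|<b\}$ with $a>0$ and $b^n-a^n=1$. We match the radius $r$ in $D$ with the radius $\rho$ in $B$ through
\[
s=\frac{r^n-a^n}n=\frac{\rho^n}n\in\Big[0,\frac1n\Big].
\]
Then $ds=r^{n-1}dr=\rho^{n-1}d\rho$ and $\rho<r$.

\smallskip
\emph{Case 1: $\gamma\geq0$.} We use a radial version of the comparison in \cite{Sz,T}. The function $p(s)=r^{n-1}u'(r)$ is smooth and vanishes at $s=0$ and $s=1/n$. We have
\[
\Delta u=\frac{dp}{ds},\qquad|u'|=|p|\,r^{1-n},\qquad u=-\int_s^{1/n}p\,r^{2-2n}\,ds .
\]
Define a radial function on $B$ by $v=\int_s^{1/n}|p|\,\rho^{2-2n}\,ds$. Then $v'(\rho)=-|p|\rho^{1-n}$. Since $|p|$ is Lipschitz in $s$ and $|p|\leq C\rho^n$, both $v''$ and $v'/\rho$ are bounded. Also $v(1)=v'(1)=0$, so $v\in H^2_0(B)$. Comparing the formulas for $u$ and $v$, we see that
\[
\|\Delta v\|=\|\Delta u\|,\qquad\|\nabla v\|>\|\nabla u\|,\qquad\|v\|>\|u\| .
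\]
The nonnegative numbers $\tau$ and $\gamma$ are not both zero, because $Q(u)=0$ and $\Delta u\neq0$. Hence $Q(v)<Q(u)=0$, which is impossible.

\smallskip
\emph{Case 2: $\gamma<0$.} Put $\mu=\|\Delta u+\frac\tau2u\|/\|u\|$. This number is positive, since otherwise $u$ would solve a second order linear equation with zero Cauchy data at $r=a$. By \eqref{eq:E} we have $\gamma=\mu^2-\tau^2/4$, so $\mu<\tau/2$. Set
\[
\alpha=\frac\tau2+\mu,\qquad\beta=\frac\tau2-\mu .
\]
Since $\frac{n-5}{n-3}\,2^{2/n}<e^{-2/(n-3)}e^{2/n}<1$, we have $\tau/2<\lambda_1$. By \eqref{eq:E} again, $\mu$ is at most $\|\Delta\psi+\frac\tau2\psi\|/\|\psi\|$ for the function $\psi$ in \eqref{eq:psi}, and this quotient is less than $\lambda_2-\tau/2$. Therefore
\begin{equation}\label{eq:ab}
0<\beta<\lambda_1,\qquad\beta<\alpha<\lambda_2 .
\end{equation}

The equation for $u$ factors as $(\Delta+\alpha)(\Delta+\beta)u=0$. So the radial functions
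\[
y=\Delta u+\alpha u,\qquad z=\Delta u+\beta u
\]
satisfy $\Delta y+\beta y=0$ and $\Delta z+\alpha z=0$ on $[a,b]$. Neither is identically zero, again because $u(a)=u'(a)=0$. Thus their zeros are simple. At $r=a$ and $r=b$ we have $y=z=\Delta u$ and $y'=z'$. Consequently $W=r^{n-1}(yz'-zy')$ satisfies
\begin{equation}\label{eq:W}
W'=-(\alpha-\beta)r^{n-1}yz,\qquad W(a)=W(b)=0 .
\end{equation}

We next bound the number of zeros. Let $g$ be a nonzero radial solution of $\Delta g+kg=0$ on $[a,b]$. Call an interval $(c,d)\subset(a,b)$ \emph{admissible} for $g$ if $g(d)=0$ and if either $g(c)=0$, or $c=a$ and $g(a)g'(a)\geq0$. On such an interval, integration by parts gives
\[
\int_c^d(g')^2r^{n-1}dr\leq k\int_c^dg^2r^{n-1}dr .
\]
Regard $g\mathbf 1_{(c,d)}$ as a function of $\rho$. It then belongs to $H^1_0(B)$. Its $L^2$ norm is unchanged, and its Dirichlet integral does not increase because $dr/d\rho\leq1$. By the min-max principle for radial functions on $B$, the existence of $\ell$ disjoint admissible intervals implies $k\geq\lambda_\ell$. So \eqref{eq:ab} shows that
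\begin{enumerate}
\item[(i)] $y$ has at most one zero in $[a,b]$;
\item[(ii)] $z$ does not have two disjoint admissible intervals. In particular it has at most two zeros in $[a,b]$.
\end{enumerate}

Lemma \ref{lem:had}, applied with $Z=x/|x|^n$, gives $|y(a)|=|y(b)|$. By (i) this value is not zero. Multiplying $u$ by a constant, we may assume that $y(a)=1$ and $y(b)=\pm1$.

Suppose that $y(b)=1$. Then $y>0$ by (i), so $r^{n-1}y'$ is strictly decreasing. By Rolle's theorem it vanishes somewhere in $(a,b)$. Hence $z'(a)=y'(a)>0$. By \eqref{eq:W} the function $z$ changes sign. As $z(a)=z(b)=1$, it has two zeros $r_1<r_2$. Then $(a,r_1)$ and $(r_1,r_2)$ are both admissible for $z$, contrary to (ii).

Suppose that $y(b)=-1$. By (i) and (ii), $y$ has exactly one zero $r_1$ and $z$ has exactly one zero $r_2$. Since $y'(r_1)<0$, we have
\[
W(r_1)=r_1^{n-1}|y'(r_1)|\,z(r_1).
\]
If $r_2\geq r_1$, this is nonnegative. But then $yz>0$ on $(a,r_1)$, and \eqref{eq:W} gives $W(r_1)<0$. If $r_2<r_1$, it is negative. But then $yz>0$ on $(r_1,b)$, and \eqref{eq:W} gives $W(r_1)>0$. Both alternatives are impossible, so $D$ is not a shell.
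\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{prop:exist} there is a minimizer in $\A$. By Lemmas \ref{lem:radial}, \ref{lem:shell} and \ref{lem:ball}, every minimizer belongs, after a translation, to $H^2_0(B)$ and is nonzero almost everywhere in $B$. Hence $\gamma=\Gamma(B,\tau)$, which gives \eqref{eq:main}. If equality holds for $\Omega$, then a first eigenfunction of $\Omega$ is a minimizer in $\A$. So $\Omega$ contains almost every point of some unit ball. Since $|\Omega|=|B|$, the two sets differ by a null set.
\end{proof}

\section{The range of compressions and a question}\label{sec4}

We now compare $\tau_n$ with the buckling load, and show that Theorem \ref{thm1} cannot be extended much further in high dimensions.

\subsection{Compressions up to the buckling load}

\begin{proof}[Proof of Corollary \ref{cor1}]
It is enough to show that $\tau_n>\Lambda_n$ for $n\geq8$. For $n=8$, the values $j_{3,1}=6.3801\ldots$ and $j_{4,1}=7.5883\ldots$ give
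\[
\frac{\Lambda_8}{\lambda_1}<\Big(\frac{7.59}{6.38}\Big)^2<1.42<\frac65\,2^{1/4}=\frac{\tau_8}{\lambda_1}.
\]
In general $\lambda_1$ and $\Lambda_n$ are the first two distinct eigenvalues of the Dirichlet Laplacian on $B$. The Payne--P\'olya--Weinberger inequality \cite{PPW,Th} says that their ratio is at most $1+4/n$. For $n\geq9$ it follows that
\[
\frac{\tau_n}{\lambda_1}\geq\frac43\,2^{2/n}>\frac43\Big(1+\frac1n\Big)>1+\frac4n\geq\frac{\Lambda_n}{\lambda_1}.\qedhere
\]
\end{proof}

\subsection{A compression for which the ball is not optimal}

The value $\tau=\lambda_1+\lambda_2$ corresponds to the first crossing of a radial and a nonradial branch in the spectrum of the ball, as described by De Coster, Nicaise and Troestler \cite{DNT}. The following argument does not use that description.

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\tau=\lambda_1+\lambda_2$, and suppose that \eqref{eq:main} holds for all $\Omega$ with $|\Omega|=|B|$. Let $\mathcal E\subset C^\infty(\overline B)$ be the first eigenspace of \eqref{eq:pde} on $B$. By separation of variables it is spanned by functions $v=f(r)Y(\omega)$, where $Y$ is a spherical harmonic. We claim that each such $v$ satisfies $\Delta v=0$ on $\pt B$.

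Apply Lemma \ref{lem:had} with $Z$ the gradient of a homogeneous harmonic polynomial. It shows that the restriction of $(\Delta v)^2$ to $\pt B$ is orthogonal to all spherical harmonics of positive degree, so it is constant. If $Y$ has positive degree, then $Y$ vanishes somewhere, and the constant is zero.

If $v$ is radial, expand it as $v=\sum c_k\phi_k$. Then
\[
E(v)+\lambda_1\lambda_2\|v\|^2=\sum_k(\lambda_k-\lambda_1)(\lambda_k-\lambda_2)c_k^2 .
\]
The same formula for the function $\psi$ in \eqref{eq:psi} shows that $\Gamma(B,\tau)\leq-\lambda_1\lambda_2$. So the left side is at most zero, and $c_k=0$ for $k\geq3$. Again $\Delta v=0$ on $\pt B$, and the claim is proved.

It follows that every $v\in\mathcal E$ has $\nabla^2v=0$ on $\pt B$. Then each $\pt_iv$ solves \eqref{eq:pde} with the same eigenvalue, that is, $\pt_iv\in\mathcal E$. By induction, all derivatives of every $v\in\mathcal E$ vanish on $\pt B$. For $v=f(r)Y(\omega)$, the function $f$ thus solves a linear fourth order equation on $(0,1]$ with zero Cauchy data at $r=1$. Hence $\mathcal E=\{0\}$, a contradiction.

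This proves $T_n\leq\lambda_1+\lambda_2$, and Theorem \ref{thm1} gives $T_n\geq\tau_n$. For fixed $k$ we have $j_{\nu,k}/\nu\to1$ as $\nu\to\infty$. Therefore both $\tau_n/\Lambda_n$ and $(\lambda_1+\lambda_2)/\Lambda_n$ tend to $2$.
\end{proof}

\subsection{An open question}

We expect that the restriction on the dimension in Corollary \ref{cor1} comes only from the method.

\begin{conj}
Inequality \eqref{eq:main} holds for all $0\leq\tau\leq\Lambda_n$ also when $2\leq n\leq7$.
\end{conj}

The proof above falls short of this for two different reasons.
\begin{enumerate}
\item For $n=6,7$ the coefficient $\kappa$ is positive, but $\kappa\,2^{2/n}\lambda_1$ is smaller than $\Lambda_n$.
\item In \eqref{eq:trace} the term $\int|\nabla_Sw|^2/r^2$ has total coefficient $-4(n-5)$. It disappears for $n=5$ and has the unfavorable sign for $n\leq4$, so other deformations seem to be needed there.
\end{enumerate}

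\end{document}
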